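\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{trm}{Theorem}[section]
\newtheorem{lem}[trm]{Lemma}
\newtheorem{prop}[trm]{Proposition}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\begin{center}
\Large{Lipschitz convergence of Riemannian $n$-manifolds\\ under a uniform total curvature bound}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study non-collapsed closed Riemannian $n$-manifolds, $n\ge3$, with uniformly bounded total curvature $\int|\Rm|^{n/2}$ and classify their Gromov-Hausdorff limits up to bi-Lipschitz equivalence. No bound on the Ricci curvature or the Sobolev constant is assumed. The key step is a higher-dimensional Bonk-Lang theorem: a non-collapsed ball of small total curvature has a bi-Lipschitz chart with constant close to one. Under a linear contractibility bound we obtain Lipschitz stability and finiteness for $n\neq4$, which extends a theorem of Burago on surfaces.
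\end{abstract}

\section{Introduction}
Alexandrov's theory of surfaces with bounded curvature rests on the fact that the integral $\int|K|$ controls the metric of a surface \cite{AZ67}. Shioya determined the topology of the Gromov-Hausdorff limits of closed surfaces under a bound on this integral \cite{Shi99}. Dott described their geometry in the case that small loops are uniformly contractible \cite{Dot25}.

For surfaces the control even reaches the Lipschitz level. After work of Toro, M\"uller-\v{S}ver\'ak and Fu \cite{Tor94,MS95,Fu98}, Bonk and Lang proved that a complete surface homeomorphic to the plane with $\int K^+<2\pi$ and $\int K^-<\infty$ is bi-Lipschitz equivalent to $\R^2$ \cite{BL03}. Burago showed that homeomorphic closed surfaces with bounded diameter and total curvature are uniformly bi-Lipschitz equivalent, provided that short simple closed curves bound discs with $\int K^+\le2\pi-\eps$ \cite{Bur04}.

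How much of this picture survives in dimension $n\ge3$? We consider closed connected Riemannian $n$-manifolds $M$ of diameter one with two properties:
\begin{itemize}
\item[1)] The scale-invariant \emph{total curvature} $\int_M|\Rm|^{n/2}$ is at most $E$.
\item[2)] Every ball of radius $r\le1$ has volume at least $vr^n$.
\end{itemize}
Their class is denoted by $\cR(n,E,v)$.

Anderson and Cheeger studied such manifolds under a two-sided Ricci bound \cite{AC91}, and Jiang and Wei under a lower one \cite{JW24}. Ricci flow was used to smooth metrics of small total curvature in \cite{Yan92,CCL21,CHL22}. The closest earlier work is that of Lee and Lee \cite{LL25}. Assuming a Sobolev inequality and an upper volume bound as well, they prove compactness. They also show that a complete manifold with these bounds and small total curvature is diffeomorphic to $\R^n$.

The distance estimates in this line of work are of H\"older type, and there is a reason for that. A function $u$ can be small in $W^{2,n/2}(\R^n)$ and large in $L^\infty$. Then $e^{2u}|dx|^2$ has small total curvature, but the obvious coordinates have a large Lipschitz distortion. Bi-Lipschitz charts are known for conformally flat metrics of small total $Q$-curvature \cite{BHS08}. A recent preprint constructs them at regular points of non-collapsed spaces with a lower Ricci bound \cite{OAI26}. Neither hypothesis is available in $\cR(n,E,v)$.

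Our first result shows that such charts exist nevertheless.

\begin{trm}\label{trm_chart}
Let $n\ge3$, $v>0$ and $0<\eta\le1$. There are $\eps(n,v,\eta)>0$ and $c(n,v)>0$ for which the following hold:
\begin{itemize}
\item[1)] Let $B(o,R)$ be a relatively compact ball of total curvature at most $\eps$ in a Riemannian $n$-manifold. Assume that every ball of radius $r\le R$ contained in it has volume at least $vr^n$. Then the Euclidean ball of radius $cR$ has a smooth $(1+\eta)$-bi-Lipschitz embedding which sends $0$ to $o$ and whose image contains $B(o,cR/2)$.
\item[2)] A complete connected Riemannian $n$-manifold of total curvature at most $\eps$, in which all balls have volume at least $vr^n$, is $(1+\eta)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{itemize}
\end{trm}

To describe the limit spaces, let $O$ be a closed, possibly disconnected, Riemannian $n$-orbifold with isolated singularities. Every point of $O$ has a \emph{link} $\mathbb S^{n-1}/\Gamma$, where $\Gamma\subset O(n)$ acts freely. A connected length space obtained from $O$ by identifying finitely many points is called a \emph{multifold} (cf.\ \cite{TV05}). We call it \emph{fillable} if, at each of its points, the disjoint union of the links of the preimages bounds a compact smooth manifold. Our main result is the following.

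\begin{trm}\label{trm_main}
Every sequence in $\cR(n,E,v)$, $n\ge3$, has a subsequence $M_i$ converging in the Gromov-Hausdorff sense to a space $X$ with these properties:
\begin{itemize}
\item[1)] $X$ is bi-Lipschitz homeomorphic to a fillable multifold.
\item[2)] There are a finite set $\Sigma\subset X$ and $\Lambda\ge1$ such that every compact subset of $X\setminus\Sigma$ has, for large $i$, $\Lambda$-bi-Lipschitz embeddings into $M_i$ whose additive distortion tends to zero.
\item[3)] For each $\eta\in(0,1]$, all but at most $E/\eps(n,v,\eta)$ points of $X$ have a neighborhood that is $(1+\eta)$-bi-Lipschitz to a Euclidean ball.
\end{itemize}
\end{trm}

Up to bi-Lipschitz equivalence this description is exact:

\begin{trm}\label{trm_converse}
Every fillable multifold of dimension $n\ge3$ is bi-Lipschitz homeomorphic to the limit of a sequence in $\cR(n,E,v)$ for some $E$ and $v$.
\end{trm}

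Finally we add a contractibility bound:
\begin{itemize}
\item[3)] Every ball of radius $r\le1/\kappa$ is contractible in the concentric ball of radius $\kappa r$.
\end{itemize}
This condition implies the volume bound 2) with $v=v(n,\kappa)$ \cite{GP92}. It rules out all degenerations, and we obtain the analogue of Burago's theorem.

\begin{trm}\label{trm_stable}
Let $n\ge3$ and $n\neq4$. There are $\Lambda\ge1$ and finitely many closed Riemannian manifolds, depending only on $n,E,v,\kappa$, such that every manifold in $\cR(n,E,v)$ satisfying 3) is $\Lambda$-bi-Lipschitz homeomorphic to one of them. If such manifolds $M_i$ converge to $X$, then $M_i$ is $\Lambda^2$-bi-Lipschitz homeomorphic to $X$ for large $i$.
\end{trm}

For $n=4$ our proof breaks down where a contractible manifold has to be recognized as a ball, and we make no claim.

\subsection{Organization}
Section \ref{sec_pre} collects standard tools. Section \ref{sec_loc} contains the two main ingredients and the proof of Theorem \ref{trm_chart}. The first ingredient is a criterion for bi-Lipschitz equivalence which allows non-summable changes of the metric. It corrects these changes by maps that are linear near well-chosen centers. Such maps recall the flows in \cite{BHS08}, and the choice of centers imitates the heavy paths of Sleator and Tarjan \cite{ST83}. The second ingredient is a monotonicity formula for a Ricci flow that is stopped where the curvature gets large. Flows on shrinking domains go back to Hochard \cite{Hoc16}.

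In Section \ref{sec_main} we prove Theorems \ref{trm_main} and \ref{trm_stable}, using a decomposition into bodies and necks in the spirit of \cite{AC91}. Theorem \ref{trm_converse} is proved in Section \ref{sec_conv}.

\section{Preliminaries}\label{sec_pre}
\subsection{Bi-Lipschitz maps}
A map is \emph{$\Lambda$-bi-Lipschitz} if it multiplies distances by factors in $[\Lambda^{-1},\Lambda]$. Its \emph{additive distortion} is the supremum of the absolute changes of distances. Compact domains with smooth boundary carry their induced length metric. We use two elementary facts. If manifolds are cut into finitely many such domains, a homeomorphism that is $\Lambda$-bi-Lipschitz between corresponding domains is $\Lambda$-bi-Lipschitz. Also, a $\Lambda$-bi-Lipschitz homeomorphism between closed Riemannian manifolds extends radially to one between the cones over them.

\subsection{Bounded geometry}
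If $B(x,r)$ is relatively compact, has volume at least $vr^n$ and satisfies $|\Rm|\le r^{-2}$, then
\begin{equation}\label{eq_cgt}
\inj(x)\ge\iota(n,v)\,r
\end{equation}
by \cite{CGT82}. Bounds on $\Rm$ and its derivatives bound the metric and its derivatives in normal coordinates. Together with a lower bound on the injectivity radius, they give pointed subconvergence in the Cheeger-Gromov sense (cf.\ \cite{Ham95b}).

Fix a smooth radial function $\psi\ge0$ of integral one, supported in the unit ball of $\R^n$, and put
\[
\mathcal S_rf(x)=\int_{T_xM}f(\exp_x(r\xi))\,\psi(\xi)\,d\xi .
\]
Suppose that $r^2|\Rm|\le\frac1{100}$ and $r^{2+j}|\nabla^j\Rm|\le A$ for $j\le m+5$ on $B(x,3r)$. If $f$ is $1$-Lipschitz there, then at $x$ we have
\begin{equation}\label{eq_smooth}
|\mathcal S_rf-f|\le r,\qquad|\nabla^j\mathcal S_rf|\le C(n,m,A)\,r^{1-j}\quad(1\le j\le m).
\end{equation}
No injectivity bound is needed, because the estimate can be checked for the pulled-back metric on $T_xM$ (cf.\ \cite{CG85}).

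\subsection{Ricci flow}
We refer to \cite{Shi89,Ham95a} for the following facts. Along a Ricci flow, $f=|\Rm|$ satisfies
\begin{equation}\label{eq_evol}
(\partial_s-\Delta)f\le C_1f^2\ \text{ where }f>0,\qquad\partial_s\,d\vol\le C_1f\,d\vol,
\end{equation}
with $C_1=C_1(n)$. There is $c_0=c_0(n)\le\frac1{200}$ such that the flow of a closed manifold with $|\Rm|\le c_0$ exists for time $3$, satisfies $|\Rm|\le2c_0$ and changes lengths by a factor of at most $1.1$.

We also need Shi's local estimates. Suppose that a flow is defined for $0\le s\le4$ near a compact initial unit ball about $x$, and that $|\Rm|\le A\le 2c_0$ there. Then $|\nabla^j\Rm|(x,s)\le C(n,j)As^{-j/2}$. The same holds on shorter time intervals.

\section{Local Lipschitz approximations}\label{sec_loc}
\subsection{Straightening a sequence of metrics}
Let $g_0,\dots,g_K$ be Riemannian metrics on a closed connected $n$-manifold $M$, and let $r_k=2^kr_0$. One should think of $g_k$ as a smoothing of $g_0$ at scale $r_k$. We put
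\[
\hat g_k=r_k^{-2}g_k,\qquad H_k=r_k^{-2}(g_{k+1}-g_k),
\]
and write $d_k$ and $B_k(x,s)$ for the distance and the balls of $\hat g_k$. Norms and derivatives of $H_k$ refer to $\hat g_k$.

\begin{prop}\label{prop_straight}
For $0<\alpha\le1$ there are $\sigma_0,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $\sigma\le\sigma_0$, let $\mu$ be a Borel measure with $\mu(M)^\alpha\le\sigma$, and let $\vartheta_k\ge0$ be functions with $\sum_k\vartheta_k\le\sigma$. Assume for $0\le k<K$:
\begin{itemize}
\item[1)] If $H_k(y)\ne0$, then $\inj_{\hat g_k}(y)\ge2$ and $|\nabla^j\Rm_{\hat g_k}|\le1$ on $B_k(y,2)$ for $j\le2$.
\item[2)] For all $x$ we have $\sup_{B_k(x,3)}(|H_k|+|\nabla H_k|)\le\mu(B_k(x,5))^\alpha+\vartheta_k(x)$.
\end{itemize}
Then there is an $e^{C\sigma}$-bi-Lipschitz diffeomorphism $\Phi\colon(M,g_K)\to(M,g_0)$. It is the identity outside the balls $B_k(y,1)$ with $H_k(y)\neq0$.
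\end{prop}

The sum $\sum_k|H_k|$ can be arbitrarily large under these assumptions, so the identity map does not work. Since $|H_k|\le2\sigma$, we may assume $d_{k+1}\le\frac35d_k$. Hence $m_k(x):=\mu(B_k(x,5))$ is non-decreasing in $k$. We put $m_k=0$ for $k<0$. The first step is to choose the points at which the metric will be corrected.

\begin{lem}\label{lem_centers}
There are finite sets $P_k\subset M$, with mutual $d_k$-distances at least $2$ within $P_k$, such that for all $x\in M$
\[
\sum_{k=0}^{K-1}m_k(x)^\alpha\min\{1,d_k(x,P_k)\}\le C(\alpha)\,\mu(M)^\alpha .
\]
\end{lem}
\begin{proof}
Fix $k$. Let $j(x)\in\{0,\dots,k+1\}$ be the least $j\ge0$ with $m_{k-j}(x)\le\frac12m_{k+1}(x)$. We build $P_k$ greedily: among the points at distance at least $2$ from those already chosen, we add one for which $j$ is maximal. For every $x$ there is then $y\in P_k$ with $d_k(x,y)<2$ and $j(y)\ge j(x)$.

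Suppose $j(x)\ge1$ and put $i=k-j(x)+1$. Then $m_i>\frac12m_{k+1}$ at both $x$ and $y$. The balls $B_i(x,5)$ and $B_i(y,5)$ both lie in $B_{k+1}(x,5)\cap B_{k+1}(y,5)$, because $\frac35\cdot7<5$. So they cannot be disjoint, and $d_i(x,y)<10$. It follows that $\min\{1,d_k(x,P_k)\}\le17(3/5)^{j(x)}$. This is also true if $j(x)=0$.

By the definition of $j(x)$, we have $m_k^\alpha\le(1-2^{-\alpha})^{-1}(m_{k+1}^\alpha-m_{k-j(x)}^\alpha)$ at $x$. Therefore the sum in question is at most
\[
C\sum_{j\ge0}(3/5)^j\sum_{k=0}^{K-1}\big(m_{k+1}(x)^\alpha-m_{k-j}(x)^\alpha\big)\le C\sum_{j\ge0}(3/5)^j(j+1)\,\mu(M)^\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_straight}]
For $y\in P_k$ with $H_k(y)\ne0$, take $\hat g_k$-normal coordinates $\xi$ at $y$ and let $A=(I+H_k(y))^{1/2}$. On $B_k(y,1)$ define
\[
\Phi_k(\xi)=\xi+\chi(|\xi|)(A-I)\xi,
\]
where $\chi$ is a fixed cut-off function equal to $1$ near $0$ and to $0$ near $1$. These balls are disjoint. Extending by the identity, we get a diffeomorphism $\Phi_k$ of $M$ if $\sigma_0$ is small.

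The tensor $T_k=r_k^{-2}(\Phi_k^*g_k-g_{k+1})$ vanishes on $P_k$ and equals $-H_k$ outside these balls. For $y\in P_k$, assumption 1) gives $|\nabla T_k|\le C|H_k(y)|+|\nabla H_k|$ on $B_k(y,1)$. Consequently, for all $z\in M$,
\begin{equation}\label{eq_error}
|T_k|(z)+d_k(\Phi_k(z),z)\le C\min\{1,d_k(z,P_k)\}\sup_{B_k(z,2)}(|H_k|+|\nabla H_k|).
\end{equation}

Put $\Phi=\Phi_0\circ\dots\circ\Phi_{K-1}$. Fix $x_K\in M$ and let $x_k=\Phi_k(x_{k+1})$. Let $e_k$ be the left side of \eqref{eq_error} at $z=x_{k+1}$. By the chain rule, it suffices to show that $\sum e_k\le C\sigma$.

We compare all $x_k$ with the last point $x_0$. The numbers $\tau_k=d_k(x_{k+1},x_0)$ satisfy $\tau_k\le e_k+\frac35\tau_{k-1}$, where $\tau_{-1}=0$. Thus $\sum\tau_k\le\frac52\sum e_k$. Since $e_k\le C\sigma$, we may also assume $\tau_k\le1$. Now \eqref{eq_error} and assumption 2) give
\[
e_k\le C\big(m_k(x_0)^\alpha+\vartheta_k(x_0)\big)\big(\min\{1,d_k(x_0,P_k)\}+\tau_k\big).
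\]
Summing over $k$ and using Lemma \ref{lem_centers}, we obtain $\sum e_k\le C\sigma+C\sigma\sum e_k$. For small $\sigma_0$ the last term can be absorbed.
\end{proof}

\subsection{Regularization by a stopped Ricci flow}
The next result says that, up to an almost isometry, the curvature is concentrated at boundedly many points.

\begin{prop}\label{prop_reg}
For $n\ge3$, $v,E>0$ and $0<\delta\le\frac1{10}$ there is a number $N_0$ with the following property. Let $(M,g)$ be a closed connected $n$-manifold and let $U\subset M$ be open with $E_U:=\int_U|\Rm|^{n/2}\le E$. Assume that every ball of radius $r\le1$ contained in $U$ has volume at least $vr^n$. Then there are a metric $g^*$ and at most $N_0E_U$ pairs $(z_i,s_i)\in M\times(0,1]$ such that:
\begin{itemize}
\item[1)] There is a $(1+\delta)$-bi-Lipschitz diffeomorphism $\Phi\colon(M,g^*)\to(M,g)$ with $\Phi(U)=U$.
\item[2)] On $U$ we have $|\nabla^j\Rm_{g^*}|\le\delta\rho_0^{-2-j}$ for $0\le j\le1/\delta$, where
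\[
\rho_0=\min\big\{1,\ d_{g^*}(\cdot,M\setminus U),\ \min_i\,(s_i+d_{g^*}(\cdot,z_i))\big\}.
\]
\end{itemize}
\end{prop}

The proof occupies the rest of this subsection. Put $p=n/2>1$ and fix an integer $J\ge1/\delta+10$. Constants $C,c$ depend only on $n,v,J$. We let $L$ be large in terms of $n,v,E,\delta$ and set
\[
\eps=e^{-L/4},\qquad r_k=2^{k-K}/L\quad(0\le k\le K).
\]
The integer $K$ depends on $(M,g)$. We take it so large that the Ricci flow of $r_0^{-2}g$ satisfies $|\nabla^j\Rm|\le\eps$ for $j\le J$ during time $3$. This is possible because that flow is a rescaling of the flow of $g$.

\subsubsection{Construction of the metrics}
We construct metrics $g_k$, auxiliary metrics $h_k$ and increasing closed \emph{frozen sets} $F_k$ with complements $U_k$, such that
\begin{equation}\label{eq_ind}
h_k=\hat g_k\ \text{ and }\ |\Rm_{h_k}|\le\eps\ \text{ on }U_k,\qquad|\Rm_{h_k}|\le c_0\ \text{ on }M.
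\end{equation}
The notation $\hat g_k,d_k,B_k,H_k$ is as before. We start with $g_0=g$, $h_0=\hat g_0$ and $F_0=M\setminus U$.

Given stage $k<K$, let $h_k(s)$, $1\le s\le4$, be the Ricci flow on $M$ with $h_k(1)=h_k$, and let $f$ be the norm of its curvature. The function $\ell_k=d_k(\cdot,F_k)$ is also the $h_k$-distance from $F_k$. It is infinite if $F_k=\emptyset$.

Suppose $F_k\ne\emptyset$. Smoothing in the metric $h_k(4)$ by \eqref{eq_smooth} gives $\tilde\ell_k$ with $|\tilde\ell_k-\ell_k|\le1$. Its gradient and Hessian are bounded by a dimensional constant in every $h_k(s)$, since $|\nabla\Rm|\le C(n)(s-1)^{-1/2}$ is integrable in time. Hence, for a suitable $C_2=C_2(n)$, the barrier
\[
\theta_k=\exp\big(C_2(s-1)-\tilde\ell_k\big)
\]
satisfies $(\partial_s-\Delta)\theta_k\ge(2C_1+1)\theta_k$. If $F_k=\emptyset$, put $\theta_k=0$.

Define $w_k=(f-\theta_k)_+$. It vanishes on $F_k$, where $\theta_k\ge e^{-1}>f$. Where $w_k>0$ we have $\theta_k<f<1$, so $f^2\le2w_k^2+2\theta_k$. There \eqref{eq_evol} gives
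\begin{equation}\label{eq_w}
(\partial_s-\Delta)w_k\le2C_1w_k^2-\theta_k .
\end{equation}
Since $w_k\le\eps$ at $s=1$, the maximum principle yields $w_k\le2\eps$. On $\{\ell_k\ge L/3\}$ we have $\theta_k\le\eps/100$ and hence $f\le3\eps$.

We claim that
\begin{equation}\label{eq_shi}
|\nabla^j\Rm_{h_k(s)}|\le C\eps\quad\text{on }\{\ell_k\ge L/2\}\text{ for }1\le s\le4,\ j\le J.
\end{equation}
For $k=0$ this holds by the choice of $K$. For $k\ge1$, the definitions below give $U_k\subset\{\ell_{k-1}>3L\}$ and $h_k=\frac14h_{k-1}(4)$ on $U_k$. So on $U_k$ the flow extends back to $s=\frac14$ as $\frac14h_{k-1}(4s)$, with $|\Rm|\le12\eps$. Shi's estimates now give \eqref{eq_shi}.

Let $Z_k$ be a maximal subset of $\{\ell_k\ge L,\ f(\cdot,4)\ge\eps/4\}$ with mutual $d_k$-distances at least $2$. Put $\ell_k'=d_k(\cdot,F_k\cup Z_k)$. Smoothing $\ell'_k$ as above, we find $\chi_k\colon M\to[0,1]$ which vanishes near $\{\ell'_k\le L\}$, equals $1$ on $\{\ell_k'\ge2L\}$, and has derivatives of orders $1,\dots,J$ bounded by $C/L$. We define
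\begin{align*}
H_k&=\chi_k\,(h_k(4)-h_k), & g_{k+1}&=g_k+r_k^2H_k,\\
F_{k+1}&=\{\ell_k'\le3L\}, & h_{k+1}&=4^{-\chi_k}(h_k+H_k).
\end{align*}
The tensor $H_k$ is supported in $\{\ell_k\ge L\}$, and \eqref{eq_shi} gives
\begin{equation}\label{eq_H}
|\nabla^jH_k|\le C\eps\qquad(j\le J).
\end{equation}
Near $\{\ell'_k\le L\}$ we have $h_{k+1}=h_k$. Elsewhere the curvature of $h_{k+1}$ is at most $C(\eps+1/L)\le c_0$. On $U_{k+1}$ we have $h_{k+1}=\frac14h_k(4)=\hat g_{k+1}$, and $f(\cdot,4)<\eps/4$ by the maximality of $Z_k$. This proves \eqref{eq_ind} at stage $k+1$. By \eqref{eq_H} we also have $d_{k+1}\le\frac35d_k$, and thus
\begin{equation}\label{eq_ell}
\ell_{k+1}\le\tfrac35\ell_k .
\end{equation}

\subsubsection{A monotonicity formula}
The following estimate needs neither a volume bound nor a Sobolev inequality. This is where $n\ge3$ enters.

\begin{lem}\label{lem_mono}
We have $\displaystyle\sum_{k<K}\int_1^4\!\int_Mw_k^{p+1}\,d\vol_{h_k(s)}\,ds\le E_U$.
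\end{lem}
\begin{proof}
Let $C_3=(2p+1)C_1+1$ and put
\[
\beta(w,s)=w^p(1-C_3sw),\qquad\mathcal E_k(s)=\int_M\beta(w_k,s)\,d\vol_{h_k(s)}.
\]
For large $L$, in the range $0\le w\le8\eps$ and $1\le s\le4$, the function $\beta$ is non-negative and convex in $w$, because $p>1$. Moreover $w^{p-1}\le\partial_w\beta\le pw^{p-1}$ there.

Convexity gives $\int\partial_w\beta\,\Delta w_k\le0$. To justify the integration by parts, first replace $\beta$ by convex functions vanishing near $w=0$; the function $w_k$ is smooth where it is positive. Using \eqref{eq_evol} and \eqref{eq_w}, and omitting the index $k$, we get in the integrated sense
\[
\mathcal E'\le\int\Big(-C_3w^{p+1}+\partial_w\beta\,(2C_1w^2-\theta)+C_1(w+\theta)\beta\Big)\le-\int w^{p+1}.
\]
In the last step we used $C_1\beta\le w^{p-1}\le\partial_w\beta$.

Next we show $\mathcal E_{k+1}(1)\le\mathcal E_k(4)$. The function $w_{k+1}$ vanishes on $F_{k+1}$. On $U_{k+1}$ we have $\ell_k>3L$, so \eqref{eq_ell} gives $\theta_{k+1}(\cdot,1)\ge4\theta_k(\cdot,4)$. Since $h_{k+1}=\frac14h_k(4)$ there, it follows that $w_{k+1}(\cdot,1)\le4w_k(\cdot,4)$. Now $\beta(4w,1)=4^p\beta(w,4)$, while the volume form is multiplied by $4^{-p}$. This proves the inequality.

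Finally $\mathcal E_0(1)\le E_U$, and the lemma follows by summation.
\end{proof}

\subsubsection{Comparison with the original metric}
Define a measure on $M$ by
\[
\mu=\sum_{k<K}\int_1^4w_k^{p+2}\,d\vol_{h_k(s)}\,ds .
\]
By Lemma \ref{lem_mono}, its mass is at most $2\eps E$. So it is small even when $E$ is large.

\begin{lem}\label{lem_compare}
For each $k\le K$ there is a $(1+\delta)$-bi-Lipschitz diffeomorphism $(M,g_k)\to(M,g)$ preserving $U$.
\end{lem}
\begin{proof}
This is trivial for $k=0$. Assuming it for some $k<K$, we verify the hypotheses of Proposition \ref{prop_straight} for the index $k$.

Let $\ell_k(y)\ge L-10$ and $s\le L/3$. The ball $B_k(y,s)$ lies in $U$ and has $g_k$-radius at most $1$. By the inductive assumption, its $\hat g_k$-volume is at least $4^{-n}vs^n$. As $C\eps\le L^{-2}$, we get $\inj_{\hat g_k}(y)\ge cL\ge2$ from \eqref{eq_cgt} and \eqref{eq_shi}. This gives hypothesis 1).

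By \eqref{eq_shi}, the function $w_k$ is $1$-Lipschitz in space and time on $B_k(y,1)\times[1,4]$. Together with the volume bound this shows, for $m\in\{p+1,p+2\}$,
\begin{equation}\label{eq_mean}
\sup_{1\le s\le4}w_k(y,s)^{m+n+1}\le C\int_1^4\!\int_{B_k(y,1)}w_k^m .
\end{equation}

If $\ell_k(x)<L-3$, then $H_k=0$ on $B_k(x,3)$. Otherwise we use $|H_k|\le C\sup_s(w_k+\theta_k)$ and \eqref{eq_mean} to get
\[
\sup_{B_k(x,4)}|H_k|\le C\mu(B_k(x,5))^{2\alpha}+Ce^{-\ell_k(x)},\qquad\alpha:=\frac1{2(p+n+3)}.
\]
Since $|\nabla^2H_k|\le1$, Taylor's formula along geodesics bounds $|\nabla H_k|$ on $B_k(x,3)$ by a constant times the square root of this supremum. So hypothesis 2) holds with a constant multiple of $\mu$, if we put $\vartheta_k=Ce^{-\ell_k/2}$ on $\{\ell_k\ge L-3\}$ and $\vartheta_k=0$ elsewhere. By \eqref{eq_ell}, $\sum_k\vartheta_k\le Ce^{-L/2}$.

Thus Proposition \ref{prop_straight} applies to $g_0,\dots,g_{k+1}$ with $\sigma=C(\eps E)^\alpha+Ce^{-L/2}$. This number does not depend on $k$ and tends to zero as $L\to\infty$. The resulting diffeomorphism is the identity outside $U$, which completes the induction.
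\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_reg}]
Put $g^*=g_K$ and take the pairs $(z,Lr_k)$ with $z\in Z_k$, $k<K$. Statement 1) is Lemma \ref{lem_compare}. At $z\in Z_k$ we have $w_k(z,4)\ge\eps/5$, and for fixed $k$ the balls $B_k(z,1)$ are disjoint. By \eqref{eq_mean} and Lemma \ref{lem_mono}, there are at most $C\eps^{-(p+n+2)}E_U$ pairs.

It remains to prove 2). Put $U_{K+1}=\emptyset$. For $k<K$ we have $g^*=g_{k+1}$ near $F_{k+1}$. We now use \eqref{eq_shi} and \eqref{eq_H}. On $\{0<\ell_k<L\}$ and on $U_K$, we use \eqref{eq_shi} from the preceding stage instead, or the choice of $K$ if $k=0$. This gives
\[
|\nabla^j\Rm_{g^*}|\le C\eps\,r_k^{-2-j}\quad\text{on }U_k\setminus U_{k+1}\qquad(k\le K,\ j\le J-2).
\]
We claim that $\rho_0\le8Lr_k$ outside $U_{k+1}$. For $k=K$ this follows from $Lr_K=1$. For $k<K$, every point of $F_{k+1}$ is joined to $F_k\cup Z_k$, inside $F_{k+1}$, by a path of $g^*$-length at most $4Lr_k$. At its endpoint $\rho_0\le4Lr_k$ by induction. Since $\rho_0$ is $1$-Lipschitz, the claim follows. Finally $C\eps(8L)^{J}\le\delta$ for large $L$.
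\end{proof}

\subsection{Bi-Lipschitz charts}
\begin{proof}[Proof of Theorem \ref{trm_chart}]
1) Rescale so that $R=2$ and put $U=B(o,2)$. By doubling a compact smooth neighborhood of $\overline U$ and extending the metric, we may assume that the manifold is closed. Apply Proposition \ref{prop_reg} with $E=1$ and a small $\delta$. If $E_U<\min\{1,1/N_0\}$, there are no pairs.

Then $\rho_0\ge\frac12$ on the unit $g^*$-ball about $o^*=\Phi^{-1}(o)$. On this ball $|\Rm_{g^*}|\le4\delta$, and its volume is at least $4^{-n}v$. By \eqref{eq_cgt}, the map $\Phi\circ\exp_{o^*}$ embeds a Euclidean ball of radius $\iota=\iota(n,v)$. For small $\delta$ it changes lengths of curves by a factor of at most $1+\eta$. Shortest paths between image points of the ball of radius $\iota/10$ stay in the image of the larger ball. So the restriction to the smaller ball is the required embedding.

2) Apply 1) with fixed $o$ and $R\to\infty$. By the Arzel\`a-Ascoli theorem, a subsequence of the embeddings converges to a $(1+\eta)$-bi-Lipschitz map from $\R^n$ onto the manifold.
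\end{proof}

\section{Description of the limit spaces}\label{sec_main}
\subsection{Geometry of the necks}\label{sec_necks}
In this subsection $\delta>0$ is small, and the constants $C,c$ depend only on $n$ and $v$.

Let $M\in\cR(n,E,v)$. We apply Proposition \ref{prop_reg} with $U=M$ and a parameter much smaller than $\delta$, and replace the metric by $g^*$, now denoted by $g$. We add one pair $(z,1)$ with arbitrary $z$. Then we successively delete each pair $(z_i,s_i)$ for which a remaining pair satisfies $s_j+d(z_i,z_j)<s_i$. This does not change $\min_i(s_i+d(\cdot,z_i))$. The number $N\ge1$ of remaining pairs is bounded in terms of $n,E,v,\delta$. Put
\[
\rho=\min_i\sqrt{s_i^2+d(\cdot,z_i)^2}.
\]
This function is $1$-Lipschitz, with $\rho\le3\rho_0\le3$ and $\rho(z_i)\ge s_i/2$. Therefore
\begin{equation}\label{eq_reg}
|\nabla^j\Rm|\le\delta\rho^{-2-j}\quad(j\le1/\delta),\qquad\inj\ge\iota\rho,
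\end{equation}
where $\iota=\iota(n,v)\le\frac1{10}$.

Smoothing cut-off functions of $\rho$ by \eqref{eq_smooth} gives a partition of unity $(\varphi_l)_{l\in\mathbb Z}$ with $\varphi_l$ supported in $\{2^{l-2}\le\rho\le2^{l+2}\}$ and $|\nabla^j\varphi_l|\le C_j2^{-lj}$. With $q_l=10^{-4}\iota\,2^l$, define
\[
\bar\rho^{\,2}=\sum_l\varphi_l\Big(\mathcal S_{q_l}(\rho^2)-q_l^2\int|\xi|^2\psi\,d\xi\Big),\qquad h=\bar\rho^{-2}g,\qquad t=\log\bar\rho .
\]
The correction term ensures that the function $|y-y_0|^2$ on flat space is reproduced exactly. We have $|\bar\rho/\rho-1|\le\frac1{100}$ and $|\nabla^j\bar\rho|\le C_j\rho^{1-j}$, for each fixed $j$ once $\delta$ is small. Hence $h$ has bounded geometry, with constants independent of $\delta$ and $N$.

Our aim is to show that $(M,h)$ consists of cylinders and a part of bounded volume. First we introduce a measure that detects the failure of $\rho$ to be the radius function of a flat cone.

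\begin{lem}\label{lem_nu}
The function $u=\rho^2/2$ satisfies $\nabla^2u\le(1+25\delta)g$. So
\[
\nu=\rho^{-n}\big(n(1+25\delta)\,d\vol-\Delta u\big)+\rho^{-n}(1-|\nabla\rho|^2)\,d\vol
\]
is a sum of two non-negative measures. For every Lipschitz function $\phi\colon M\to[0,1]$,
\begin{equation}\label{eq_flux}
\int\phi\,d\nu\le CN+C\delta\vol_h\{\phi>0\}+\int\rho^{1-n}\langle\nabla\phi,\nabla\rho\rangle\,d\vol .
\end{equation}
\end{lem}
\begin{proof}
Let $V_i$ be the set where the $i$-th pair realizes the minimum defining $\rho$. Let $\gamma$ be a unit speed shortest path from $z_i$ to a point of $V_i$. Since $\rho$ is $1$-Lipschitz,
\[
\rho(\gamma(r))\ge\max\{r,s_i/2-r\}\ge(s_i+r)/5 .
\]
So the sectional curvature at $\gamma(r)$ is at least $-25\delta(s_i+r)^{-2}$. The function $k(r)=1/r+25\delta/(s_i+r)$ satisfies $k'+k^2\ge25\delta(s_i+r)^{-2}$. By Riccati comparison, it bounds the Hessian of $d(\cdot,z_i)$ along $\gamma$ in the barrier sense. This proves the bound for $\nabla^2u$. It also bounds the polar volume density along $\gamma$ by $r^{n-1}(1+r/s_i)^{25n\delta}$.

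Almost everywhere on $V_i$ we have $1-|\nabla\rho|^2=s_i^2/\rho^2$. Integration in polar coordinates gives $\int_{V_i}\rho^{-n}(1-|\nabla\rho|^2)\le C$. Finally, integration by parts with $\nabla u=\rho\nabla\rho$ yields
\[
\int\phi\,d\nu=25n\delta\int\phi\rho^{-n}+(n+1)\int\phi\rho^{-n}(1-|\nabla\rho|^2)+\int\rho^{1-n}\langle\nabla\phi,\nabla\rho\rangle .\qedhere
\]
\end{proof}

We put $e(x)=\nu(B(x,\iota\rho(x)))$. This quantity is invariant under scaling.

\begin{lem}\label{lem_cyl}
Consider a sequence of manifolds as above with $\delta\to0$, and points $x$ in them with $e(x)\to0$. On a neighborhood of $x$ of fixed $h$-size, a subsequence of $(h,t-t(x))$ converges smoothly to a piece of the round cylinder $\mathbb S^{n-1}\times\R$ with its height function. On that neighborhood, the density of $\rho^{1-n}\langle\nabla t,\nabla\rho\rangle\,d\vol_g$ with respect to $d\vol_h$ tends to $1$ in $L^\infty$.
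\end{lem}
\begin{proof}
Rescale so that $\rho(x)=1$. By \eqref{eq_reg}, the metrics converge smoothly to the Euclidean one in normal coordinates $y$ on $B(x,\iota)$. A subsequence of $u$ converges uniformly to a function $u_\infty$ for which $u_\infty-|y|^2/2$ is concave.

The first summand of $\nu$ tends to zero, so $\Delta u_\infty=n$. Hence $u_\infty=|y-y_0|^2/2+\text{const}$. As the limit is smooth, the gradients of the semiconcave functions $u$ converge locally uniformly. The second summand of $\nu$ now gives $|\nabla u_\infty|^2=2u_\infty$, so the constant is zero. Thus $\rho$ converges to $|y-y_0|$, together with its gradient. By construction, $\bar\rho$ converges smoothly to the same function near $0$. Both claims follow.
\end{proof}

A \emph{slab} is a connected component of $t^{-1}([l,l+1])$ with $l\in\mathbb Z$. It is \emph{$c$-good} if $e<c$ at all of its points. We fix a small $c_1=c_1(n,v)$, assume $\delta\le c_1$, and write \emph{good} for $c_1$-good. Let $D=\{e\ge c_1\}$.

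By Lemma \ref{lem_cyl}, outside $D$ the norm $|\nabla t|_h$ and the sectional curvatures of the levels of $t$ in $(M,h)$ are close to $1$. By the Bonnet-Myers theorem, a good slab is therefore a product $S\times[l,l+1]$ of $h$-diameter at most $5$, with $S$ closed and connected.

The same argument applies to a point at $h$-distance more than $10$ from $D$. The level component through it is closed and has diameter less than $4$. Flowing this component along $\nabla t/|\nabla t|^2$ shows that every slab containing the point is good.

A \emph{neck} is a maximal chain $S\times[a,b]$ of adjacent good slabs. Distinct necks are disjoint. Each boundary point of a neck lies in a slab that is not good. Hence the complement of the necks and all their end slabs lie within $h$-distance $15$ of $D$.

\begin{prop}\label{prop_necks}
If $\delta\le\delta_0(n,v)$, then the following hold:
\begin{itemize}
\item[1)] Each neck is $2$-bi-Lipschitz diffeomorphic to a flat annulus
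\[
\big(\mathbb S^{n-1}/\Gamma\times[a,b],\ e^{2t}(g_{\mathrm{round}}+dt^2)\big),\qquad|\Gamma|\le C,
\]
by a map that preserves $t$.
\item[2)] There are at most $CN$ necks, and their complement has $h$-volume at most $CN$.
\end{itemize}
\end{prop}
\begin{proof}
1) As $c_1\to0$, good slabs and unions of two adjacent good slabs subconverge to products of an interval with a spherical space form. This follows from Lemma \ref{lem_cyl} and Cheeger-Gromov compactness. The space form has volume at least $c$, so there are only finitely many possibilities up to isometry.

For small $c_1$, each such piece thus has a chart from a product which preserves $t$ and in which $h$ is $C^3$-close to the product metric. On the overlap of consecutive charts, the transition map is $C^1$-close to an isometry of the cross-sections times the identity. Composing the charts successively with these isometries, we make all transition maps $C^1$-close to the identity. We then interpolate along short geodesics of the cross-section, in the middle third of each overlap. These modifications take place in disjoint regions, so errors do not accumulate. Since $g=e^{2t}h$, this proves 1).

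2) Let $c_2\le c_1$, to be chosen below. In each neck consider the $c_2$-good slabs other than the end slabs. If there are at least two, let $Q^-$ be the lowest and $Q^+$ the highest. Let $\phi$ decrease from $1$ to $0$ across $Q^-$, vanish between $Q^-$ and $Q^+$, and increase to $1$ across $Q^+$, linearly in $t$. Everywhere else put $\phi=1$. Then $\phi$ is $2$-Lipschitz for $h$ and equals $1$ on $D$. Let $I=\int\phi\,d\nu<\infty$.

For every set $D'\subset\{\phi=1,\ e\ge c\}$ we have
\begin{equation}\label{eq_cover}
\vol_h\{d_h(\cdot,D')\le30\}\le CI/c .
\end{equation}
Indeed, take a maximal disjoint family of balls $B(x,\iota\rho(x))$ with centers in $D'$. On these balls $\phi\ge\frac12$, so there are at most $2I/c$ of them. The $h$-balls of radius $32$ about their centers cover the set in \eqref{eq_cover}.

Each good slab has $h$-volume bounded below. So \eqref{eq_cover} for $D'=D$ bounds the number of necks, and the $h$-volume of their complement, by $CI/c_1$. It remains to show $I\le CN$.

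Every point with $\phi>0$ lies within $h$-distance $30$ of $\{\phi=1,\ e\ge c_2\}$. For the complement of the necks and for the end slabs, this holds because that set contains $D$. A slab of a neck on which $\phi\equiv1$ and which is not $c_2$-good meets the set. Every other slab of a neck on which $\phi\not\equiv0$ is adjacent to a slab of one of these two kinds. Hence $\vol_h\{\phi>0\}\le CI/c_2$.

The last term of \eqref{eq_flux} is the sum, over the necks in which $\phi\not\equiv1$, of
\[
\Big(\int_{Q^+}-\int_{Q^-}\Big)\rho^{1-n}\langle\nabla t,\nabla\rho\rangle\,d\vol .
\]
By Lemma \ref{lem_cyl} and the compactness used in 1), both integrals are within $\zeta$ of the same number $\vol(\mathbb S^{n-1})/|\pi_1(S)|$. Here $\zeta\to0$ as $c_2,\delta\to0$. Altogether,
\[
I\le CN+C\frac{\delta}{c_2}\,I+C\frac{\zeta}{c_1}\,I .
\]
We choose first $c_2$ and then $\delta_0$ so small that the last two terms are each at most $I/4$. This gives $I\le CN$.
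\end{proof}

\subsection{Bodies and limits}\label{sec_bodies}
From now on we fix $\delta\le\delta_0$, so that $N$ is bounded. Let $M_i$ be a sequence in $\cR(n,E,v)$, equipped with the metrics of Section \ref{sec_necks}. They are $2$-bi-Lipschitz to the original metrics. We pass to subsequences freely, and \emph{uniformly} means independently of $i$.

By Proposition \ref{prop_necks}, we can number the necks so that for each number, $b-a$ either stays bounded or tends to infinity. In the second case we delete the two end slabs. We call the remainder, again written $S\times[a,b]$, a \emph{long neck}. Its \emph{inner end} is $S\times\{a\}$ and its \emph{outer end} is $S\times\{b\}$. The closures of the components of the complement of the long necks are the \emph{bodies}. We may assume that the cross-sections and the incidences between bodies and long necks do not depend on $i$.

\begin{lem}\label{lem_body}
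After passing to a subsequence, each body is uniformly bi-Lipschitz diffeomorphic to a rescaled copy $\lambda_iW$ of a fixed compact Riemannian manifold $W$, possibly with boundary. On the body, $\rho$ is uniformly comparable to $\lambda_i$.
\end{lem}
\begin{proof}
A body is connected and has bounded $h$-volume. Its boundary components are level components of $t$, with good slabs as collars. As $h$ has bounded geometry, the body has bounded intrinsic $h$-diameter. Thus $t-\log\lambda_i$ is bounded on it for a suitable $\lambda_i$.

Apply Cheeger-Gromov compactness to $(M_i,h)$ with base points in the body, together with the functions $t-\log\lambda_i$. The boundaries converge to regular level components of the limit function. So the bodies converge to a compact domain $W$. Since $g=e^{2t}h$, the lemma follows.
\end{proof}

We may assume that every $\lambda_i$ converges, and we call a body \emph{large} if the limit is positive. Large bodies exist. Indeed, $M_i$ is covered by $N$ closed balls of radius $\max\rho$, so $\max\rho$ is bounded below; and $t$ attains its maximum in a body. Since $\rho\le3$, a large body meets long necks only in their outer ends.

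\begin{proof}[Proof of Theorem \ref{trm_main}]
For each large body, attach to every boundary component of $W$ a closed cone over the corresponding space form. The disjoint union of the resulting spaces is a closed orbifold $O$ with isolated singularities. We give it a Riemannian metric that is flat near the vertices.

Let $G_i\subset M_i$ be the union of the large bodies and the adjacent long necks. We compose the chart of each such neck with the radial extension of a uniformly bi-Lipschitz map of its cross-section, so that it matches the chart of the body at the outer end. This gives uniformly bi-Lipschitz homeomorphisms $\varphi_i$ onto $G_i$. They are defined on the complement in $O$ of balls about the vertices whose radii tend to zero.

Each component of $\overline{M_i\setminus G_i}$ is a compact manifold made of boundedly many pieces whose diameters tend to zero. Its boundary is a union of links of vertices. We identify two vertices if their links lie on the same component. This produces a fillable multifold $X'$. Let $\Sigma$ be the image of the vertices.

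From now on $M_i$ carries its original metric. Collapsing the components of $\overline{M_i\setminus G_i}$ to points, and stretching the innermost slab of each adjacent neck radially, defines uniformly Lipschitz maps $M_i\to X'$. They invert $\varphi_i$ outside neighborhoods that shrink to $\Sigma$. Conversely, a shortest path in $X'$ can be transferred to $M_i$ by $\varphi_i$, with at most one detour of length $o(1)$ for each point of $\Sigma$. Hence there is $C$ such that, on every compact subset of $X'\setminus\Sigma$ and for large $i$,
\[
C^{-1}d_{X'}(x,y)\le d_{M_i}(\varphi_i(x),\varphi_i(y))\le Cd_{X'}(x,y).
\]
By the Arzel\`a-Ascoli theorem, the middle terms subconverge locally uniformly. The limit extends to a metric $d$ on $X'$ that is bi-Lipschitz to $d_{X'}$. The images of large compact subsets of $X'\setminus\Sigma$ are almost dense in $M_i$. So $M_i$ converges to $X=(X',d)$, and 1) and 2) are proved.

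For 3), we may assume that the measures $|\Rm|^{n/2}d\vol$ converge weakly to a measure on $X$ of mass at most $E$. At most $E/\eps$ points carry mass $\eps=\eps(n,v,\eta)$ or more. Near any other point, Theorem \ref{trm_chart} applies to balls of a fixed radius in $M_i$. The resulting charts subconverge to the required chart of $X$.
\end{proof}

\subsection{The contractibility bound}
In this subsection $n\ne4$, and the $M_i$ also satisfy condition 3) of the introduction. The regularized metrics then satisfy it with a larger constant. We use two topological facts:
\begin{itemize}
\item[a)] A spherical space form of dimension $m\neq3$, $m\ge2$, that is an integral homology sphere is a sphere. Indeed, the only non-trivial perfect group acting freely and orthogonally on a sphere is the binary icosahedral group (cf.\ \cite{Wol11}). Its third homology is non-zero, which excludes $m>3$.
\item[b)] For $n\ne4$, a compact contractible smooth $n$-manifold with boundary diffeomorphic to $\mathbb S^{n-1}$ is diffeomorphic to a ball (cf.\ \cite[\S9]{Mil65} for $n\ge5$ and \cite{MT07} for $n=3$).
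\end{itemize}

\begin{lem}\label{lem_fill}
For large $i$, the outer end of each long neck $S\times[a,b]$ bounds a compact domain $Y_b$ containing the neck. This domain is uniformly bi-Lipschitz to a Euclidean ball of radius $e^b$.
\end{lem}
\begin{proof}
The inner end has diameter at most $Ce^a$, and $e^a\to0$. So it is null-homotopic in a ball $B$ of radius $C'e^a$ about one of its points. Being null-homologous modulo $2$ in $B$, it bounds a compact domain $Y_a\subset B$. On $B$ we have $\rho\le C''e^a$, while $b-a\to\infty$. Hence the neck lies outside the interior of $Y_a$. Let $Y_b$ be the union of $Y_a$ and the neck.

The ball $B$ contracts in a concentric ball of comparable radius. That ball misses the outer end and therefore lies in $Y_b$. So the inclusion $Y_a\subset Y_b$ is both a homotopy equivalence and null-homotopic. Thus $Y_a$ is contractible, and its boundary $S$ is a homology sphere. By a) and b), $S$ is a sphere and $Y_a$ is diffeomorphic to a ball.

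To obtain a uniform constant, we use induction on the number of long necks in $Y_a$. Consider the body at the inner end, with model $\lambda_iW$. It lies in $Y_a$, and $\lambda_i$ is comparable to $e^a$. Since $\rho\le C''e^a$ on $Y_a$, all other boundary components of this body are outer ends of long necks. So $Y_a$ is the union of the body and the disjoint domains bounded by these outer ends. By induction, these domains are uniformly bi-Lipschitz to balls of radius comparable to $\lambda_i$.

Extending the gluing maps radially, we see that $Y_a$ is uniformly bi-Lipschitz to $\lambda_i\widehat W$. Here $\widehat W$ is the fixed space obtained from $W$ by coning off those boundary components. Using a single index $i$, for which $Y_a$ is a smooth ball, we find that $\widehat W$ is bi-Lipschitz to a Euclidean ball. Hence $Y_a$ is uniformly bi-Lipschitz to a ball of radius $e^a$. One more radial extension makes this map agree with the chart of the neck along the inner end. This proves the claim for $Y_b$.
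\end{proof}

\begin{proof}[Proof of Theorem \ref{trm_stable}]
Choose a large body. All of its boundary components are outer ends, so $M_i$ is the union of this body and domains as in Lemma \ref{lem_fill}. As in the proof of the lemma, $M_i$ is uniformly bi-Lipschitz to a fixed space $\widehat W$. Thus every sequence in our class has a subsequence whose members are uniformly bi-Lipschitz to each other.

If the first assertion failed, we could choose $M_j$ inductively so that it is not $j$-bi-Lipschitz to any of $M_1,\dots,M_{j-1}$. This contradicts what we have just shown. Now let $M_i$ converge to $X$. By the Arzel\`a-Ascoli theorem, each of the finitely many models that occurs infinitely often in the sequence is $\Lambda$-bi-Lipschitz to $X$. This gives the second assertion.
\end{proof}

\section{A converse of the main result}\label{sec_conv}
\begin{proof}[Proof of Theorem \ref{trm_converse}]
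Let $X$ be a fillable multifold obtained from an orbifold $O$. Call a point of $X$ \emph{special} if it has several preimages or a singular one. Within the bi-Lipschitz class of $X$, we may assume that $O$ is flat near the preimages of the special points.

For each special point $x$, choose a compact manifold $W_x$ bounded by the links of its preimages. Taking connected sums, we may assume that $W_x$ is connected. Give it a metric for which each boundary component has a collar isometric to the part $\frac12\le r\le1$ of the flat cone, with the boundary at $r=1$.

For small $\lambda>0$, remove the balls of radius $\lambda$ about the preimages of each special point $x$ and glue in $\lambda W_x$. The result is a closed connected Riemannian manifold $M_\lambda$, and $M_\lambda$ converges to $X$ as $\lambda\to0$. By scale invariance, its total curvature does not depend on $\lambda$.

It remains to bound volumes from below. Let $\varrho(y)$ be $\lambda$ plus the distance from $y$ to the inserted pieces. At scale $\varrho(y)$, the geometry near $y$ is bounded independently of $\lambda$. So $\vol B(y,r)\ge cr^n$ whenever $r\le C\varrho(y)$, for any fixed $C$. If $C$ is large and $C\varrho(y)<r\le\operatorname{diam}M_\lambda$, then $B(y,r/2)$ contains a point $y'$ in one of the cones with $\varrho(y')\ge cr$. The previous case, applied at $y'$, gives the bound again. After rescaling to diameter one, all $M_\lambda$ lie in one class $\cR(n,E,v)$.
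\end{proof}

\end{document}
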